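\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\sg}{\mathfrak s}
\newcommand{\ocal}{\mathcal O}
\newcommand{\bcal}{\mathcal B}
\newcommand{\ecal}{\mathcal E}
\newcommand{\rcal}{\mathcal R}
\newcommand{\lcal}{\mathcal L}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\WF}{WF}

\begin{document}

\title[Sup norms up to the boundary]{Sup norms of eigenfunctions and their Cauchy data on
manifolds with smooth boundary and on dispersing billiards}
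\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact Riemannian manifold with arbitrary smooth boundary, the Cauchy data of
Dirichlet or Neumann eigenfunctions have less than maximal sup norm growth unless some boundary point
has a set of recurrent billiard directions of positive measure. Sogge and Zelditch obtained this for
concave boundaries, with looping directions in place of recurrent ones. For dispersing billiards in
nonpositive curvature we improve the universal bound by a factor $\sqrt{\log\la}$. Both estimates hold
for spectral clusters and are uniform from the interior up to the boundary. They settle two conjectures
of Jung and Zelditch. The proofs rest on a formula for point values in terms of transversally reflected
spherical waves, and need no glancing parametrix.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected $C^\infty$ Riemannian manifold of dimension $n\ge2$, with $C^\infty$
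boundary $\p M$ and interior $M^\circ$. Let $\{\phi_j\}$ be a real orthonormal basis of solutions of
$$-\Delta\phi_j=\la_j^2\phi_j,\qquad \phi_j|_{\p M}=0\ \text{ (Dirichlet)}\quad\text{or}\quad
\p_N\phi_j|_{\p M}=0\ \text{ (Neumann)},$$
where $N$ is the outward unit normal, and put $P=\sqrt{-\Delta}$. The boundary trace $\phi_j^b$ is the
half of the Cauchy data that is not prescribed: $\phi_j|_{\p M}$ for Neumann conditions and
$\p_N\phi_j|_{\p M}$ for Dirichlet conditions. We control both at once, together with interior values,
by studying
$$\Sigma(\la,\delta;x)=\sum_{|\la_j-\la|\le\delta}\Big(\phi_j(x)^2+\la^{-2}|\nabla\phi_j(x)|^2\Big),
\qquad x\in M.$$
The universal estimate is $\Sigma(\la,1;x)=O(\la^{n-1})$ (see \cite{Gr,So1}, or Lemma \ref{MASS} below).
Our purpose is to improve it, in terms of the billiard flow, when $\delta$ is small.

\subsection{Statement of results}

We begin with what is known. On a closed manifold, Sogge and Zelditch \cite{SZ1} showed that
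$\|\phi_j\|_\infty=o(\la_j^{(n-1)/2})$ if the looping directions at each point have measure zero.
Looping was weakened to recurrence in \cite{STZ}. It was weakened further, to the existence of an absolutely continuous
invariant measure for the first return map, in \cite{SZ2} for analytic metrics and by Galkowski
\cite{Ga} for smooth ones. In nonpositive curvature B\'erard \cite{Be} gained a factor
$\sqrt{\log\la}$; see \cite{CG,Zh} for later developments on closed manifolds.

For manifolds with boundary, the closest earlier result is the main theorem of Sogge and Zelditch
\cite{SZ3}. It says that if $\p M$ is \emph{concave} and has no self-focal points, then
\begin{equation}\label{LITTLEO}
\sup_{\p M}|\phi_j^b|=o\big(\la_j^{\frac{n-1}2}\big)\ \text{ (Neumann)},\qquad
\sup_{\p M}|\phi_j^b|=o\big(\la_j^{\frac{n+1}2}\big)\ \text{ (Dirichlet)}.
\end{equation}
The proof uses the Melrose--Taylor diffractive parametrix. A statement of this kind for Euclidean domains
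had been announced as work in progress in \cite{Ze}; we know of no published proof of it. Jung and
Zelditch \cite{JZ} conjectured that concavity is unnecessary, a possibility also raised in \cite{SZ3}.
They conjectured in addition that B\'erard's gain holds for the Cauchy data on Sinai--Lorentz billiards.
We prove both conjectures in a stronger form.

\subsection{Maximal growth requires recurrence, for every smooth boundary}

By a billiard trajectory we mean a unit speed generalized geodesic in the sense of Melrose and
Sj\"ostrand \cite{MS1,MS2}, \cite[\S24.3]{Ho}. It may reflect, graze or glide. It is determined by its
initial data if no geodesic has contact of infinite order with $\p M$, for instance if $\p M$ is
strictly concave or strictly convex. In general it need not be.

Let $S_x$ be the unit sphere of $T_xM$ if $x\in M^\circ$, and the open inward hemisphere if $x\in\p M$.
We write $|\cdot|$ for surface measure on $S_x$. Let $\lcal_x$ be the set of $\om\in S_x$ for which some
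trajectory starting at $(x,\om)$ comes back to $x$. The point $x$ is \emph{self-focal} if $|\lcal_x|>0$.

\begin{defin}
A direction $\om\in S_x$ is \emph{recurrent} if, for every neighborhood $V\subset S_x$ of $\om$ and every
$T$, some trajectory starting at $(x,\om)$ leaves $x$ in a direction of $V$ at a time $t\ge T$. The set of
recurrent directions is denoted by $\rcal_x$. Thus $\rcal_x\subset\lcal_x$.
\end{defin}

There is a positive lower bound for the lengths of loops at $x$. This is clear if $x\in M^\circ$. If
$x\in\p M$, either the trajectory starts at a definite angle to $\p M$, or its tangential velocity, which
is Lipschitz in time, has length at least $1/2$; in neither case can it return quickly. So when
trajectories are unique there is a partially defined, injective, Borel \emph{first return map} $\eta_x$.
It sends $\om\in S_x$ to the next direction of $S_x$ in which the trajectory leaves $x$. A measure $\nu$
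on $S_x$ is \emph{invariant} if $\nu(\eta_x^{-1}D)=\nu(D)$ for all Borel sets $D\subset S_x$.

\begin{theorem}\label{GENERAL}
Let $(M,g)$ have arbitrary smooth boundary, and let $x_0$ be an interior or boundary point. Assume one of
the following:
\begin{itemize}
\item[(a)] $|\rcal_{x_0}|=0$;
\item[(b)] billiard trajectories are determined by their initial data, and every finite
$\eta_{x_0}$-invariant Borel measure on $S_{x_0}$ is singular with respect to surface measure.
\end{itemize}
Then for each $\e>0$ there are $\delta>0$, $\Lambda<\infty$ and a neighborhood $U$ of $x_0$ in $M$ such that
$$\Sigma(\la,\delta;x)\le\e\la^{n-1}\qquad\text{for } x\in U,\ \la\ge\Lambda .$$
\end{theorem}

By compactness we obtain:

\begin{cor}\label{COR}
If every point of $\p M$ satisfies {\rm(a)} or {\rm(b)}, and in particular if $\p M$ has no self-focal
points, then \eqref{LITTLEO} holds. If every point of $M$ satisfies {\rm(a)} or {\rm(b)}, then
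$\|\phi_j\|_{L^\infty(M)}=o(\la_j^{(n-1)/2})$.
\end{cor}

\subsection{Dispersing billiards obey B\'erard's bound}

Let $X$ be a closed manifold of nonpositive sectional curvature. We call $M$ a \emph{dispersing billiard}
if it is obtained by removing from $X$ finitely many smooth open domains with disjoint closures, such that
the closure of each lift to the universal cover is a compact convex set whose boundary has positive
definite second fundamental form. No finite horizon condition is imposed. Sinai billiards on flat tori
are the standard examples, and this is the class for which \cite{SZ3} was designed.

\begin{theorem}\label{LOG}
If $M$ is a dispersing billiard, then for either boundary condition and all large $\la$,
$$\sup_{x\in M}\Sigma\Big(\la,\frac1{\log\la};x\Big)\le C\,\frac{\la^{n-1}}{\log\la}.$$
In particular
$$\|\phi_j\|_{L^\infty(M)}+\la_j^{-1}\|\nabla\phi_j\|_{L^\infty(M)}
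\le C\,\frac{\la_j^{(n-1)/2}}{\sqrt{\log\la_j}},$$
and the bounds \eqref{LITTLEO} improve by the factor $(\log\la_j)^{-1/2}$.
\end{theorem}

The first estimate is sharp on every dispersing billiard. Indeed, by Weyl's law one of the
$O(\la\log\la)$ windows covering $[\la,2\la]$ contains at least $c\la^{n-1}/\log\la$ eigenvalues, and we
may integrate $\Sigma$ over $M$.

\subsection{Sketch of the proofs}

Put $h=\la^{-1}$. A spectral cluster has mass $O(r)$ in each ball of radius $r\ge h$ (Section
\ref{MASSSECT}). On a ball slightly larger than a wavelength it nearly solves the flat Helmholtz equation,
so its value at the center $x$ is a pairing with a spherical wave. By the mass bound, deleting a set of
directions of measure $\e$ from this wave changes the value by $O(\sqrt\e\,h^{(1-n)/2})$. We may therefore
delete the directions that glance at the boundary near $x$, and move the remaining wave outward by
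geometric optics. The result, Proposition \ref{POINT}, is uniform in the distance from $x$ to $\p M$.

For Theorem \ref{GENERAL} we combine this formula with a defect measure in the interior. All that is
needed about later glancing is the propagation of singularities (Section \ref{DEFSECT}). For Theorem
\ref{LOG} we also delete the directions that come close to glancing before time $T=c\log\la$, which have
measure $O(e^{-T})$ (Section \ref{GEOMSECT}). The rest of the wave can then be followed up to time $T$
(Section \ref{LOGSECT}).

Several ingredients come from earlier work. Relating sup norms to the mass of a defect measure on the
flow-out of a point, and then using Poincar\'e recurrence, is the method of \cite{GT,Ga}. Discarding a
small set of directions goes back to \cite{SZ1} and was made quantitative in \cite{CG}. Doubling to a
Lipschitz metric is used in \cite{SS}. Replacing the parametrix by a scaling argument in the manner of
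Seeley and Melrose is suggested in \cite{SZ3}, and scaling is basic to Ivrii's pointwise asymptotics near
a boundary \cite{Iv}. The last step of Theorem \ref{LOG} follows the scheme of \cite{Be}.

\subsection{Examples}

Let $M\subset\R^n$ be convex, with real analytic boundary of positive curvature, and let $q\in\p M$. The
$k$th collision point $q_k(\om)$ is analytic on the connected set $S_q$. It is not identically $q$, because
the first $k$ chords become arbitrarily short as $\om$ becomes tangent. Hence $|\lcal_q|=0$, and
\eqref{LITTLEO} holds, as was announced in \cite{Ze}. At a focus of a non-circular ellipse every direction
loops, but only the two directions along the major axis are recurrent, so Theorem \ref{GENERAL} applies.
Some dynamical hypothesis is necessary, since the hemisphere saturates the universal bounds \cite{SZ3}.

\subsection{Two questions}

We do not treat corners, or boundaries of limited smoothness such as the stadium, and we ask whether
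Theorem \ref{GENERAL} extends to them. We also do not know whether the uniqueness assumption in (b) can be
removed by a suitable notion of invariance.

\section{Mass of spectral clusters in small balls}\label{MASSSECT}

Throughout, $\la$ is large, $h=\la^{-1}$, and $\|\cdot\|$ is the norm of $L^2(M)$. Constants $C,c$ depend
only on $(M,g)$ unless we say otherwise. Let $V_\la$ be the real span of the $\phi_j$ with
$|\la_j-\la|\le1$. For $u\in V_\la$ we write
\begin{equation}\label{F}
F=(h^2\Delta+1)u,\qquad\text{so that}\quad F\in V_\la,\quad \|F\|\le3h\|u\|.
\end{equation}

Let $\widetilde M$ be the double of $M$, with the smooth structure given by Fermi coordinates. The doubled
metric is Lipschitz, and smooth on each side of $\p M$. Put $\sg=-1$ for Dirichlet and $\sg=1$ for Neumann
conditions, and let $\tilde u$ be the extension of $u$ with parity $\sg$. Then $\tilde u$ is $C^1$ and
piecewise smooth, and $(h^2\Delta+1)\tilde u=\tilde F$ on $\widetilde M$.

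Fix a finite atlas of $\widetilde M$ whose charts are either Fermi charts or disjoint from $\p M$. Near
$x\in M$ we use any of these charts that contains a ball of a fixed radius about $x$. After an affine
change of coordinates depending continuously on $x$, we have $x=0$ and $g(0)=I$, and the coordinates $y$
are defined for $|y|\le2\rho_0$, with $\rho_0$ fixed. In a Fermi chart we arrange that
$M=\{y_n\ge-\operatorname{dist}(x,\p M)\}$ and that $g=dy_n^2+g'$ with $g'$ tangential.

\begin{lemma}\label{MASS}
Let $u\in V_\la$, $\|u\|=1$, $x\in M$ and $r\ge h$. Then
\begin{gather}
\int_{B(x,r)}\big(u^2+|h\nabla u|^2\big)\le Cr,\qquad \int_{\p M\cap B(x,r)}u^2\le Cr/h,\label{M1}\\
|(h\p)^\alpha u(x)|\le Ch^{\frac{1-n}2}\quad(|\alpha|\le2),\label{M2}\\
h|\nabla u(x)|\le C\sup_{B(x,h)}|u|+Ch^{\frac{3-n}2}.\label{M3}
\end{gather}
\end{lemma}

For eigenfunctions, the first bound is due to Sogge \cite{So2} on closed manifolds, and to Christianson
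and Toth \cite{CT} on manifolds with boundary of dimension $n\ge3$. We need it for clusters in all
dimensions, and give a proof by a Morawetz multiplier in the spirit of \cite{PV}.

\begin{proof}
We work on the double and drop the tildes. With $m=\sqrt{\det g}$ and $a^{ij}=mg^{ij}$, the equation is
$h^2\p_i(a^{ij}\p_ju)+mu=mF$. Let $K$ be a large constant, and put
$$q(r)=r^{-1}\int_{|y|\le r}(u^2+|h\p u|^2)\,dy,\qquad q^*=\sup_{Kh\le r\le2\rho_0}q(r)<\infty.$$
Clearly $q(r)\le C$ for $r\ge\rho_0/2$. For $Kh\le r\le\rho_0/2$ consider the vector field
$Z=\zeta(y/\rho_0)\,(r^2+|y|^2)^{-1/2}\,y$, where $\zeta\in C_0^\infty(|y|<2)$ equals $1$ for $|y|\le1$.
Multiplying the equation by $Zu+\frac12u\dv Z$ and integrating by parts gives
\begin{multline*}
\int a^{ij}\p_iZ^k\,h\p_ju\,h\p_ku=\frac12\int(Za^{ij})\,h\p_iu\,h\p_ju-\frac12\int(Zm)u^2\\
-\frac h2\int a^{ij}(\p_i\dv Z)\,u\,h\p_ju-\int mF\big(Zu+\tfrac12u\dv Z\big).
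\end{multline*}
We have $|Z|\le1$ and $|\p^\alpha Z|\le C(r+|y|)^{-|\alpha|}$. On the right, the first two terms are
$O(1)$ because the coefficients are Lipschitz, and the last is $O(1)$ by \eqref{F}. By a dyadic
decomposition the third is at most $Ch\sum_{l\ge0}(2^lr)^{-1}q^*\le Cq^*/K$. On the left we may replace
$a^{ij}$ by $\delta^{ij}$ with an error $O(1)$, since $|a^{ij}-\delta^{ij}|\le C|y|$. For $|y|\le\rho_0$
the matrix $(\p_iZ^k)$ is at least $r^2(r^2+|y|^2)^{-3/2}I$, and elsewhere it is bounded. Hence
$$r^{-1}\int_{|y|\le2r}|h\p u|^2\le C+Cq^*/K.$$
Multiplying the equation by $\zeta(y/r)^2u$ gives
$$\int_{|y|\le r}u^2\le C\int_{|y|\le2r}\Big(|h\p u|^2+\frac hr|u|\,|h\p u|\Big)+Ch.$$
Thus $q^*\le C+Cq^*/K$, and $q^*\le C$ once $K$ is fixed large enough. This proves the first bound in
\eqref{M1}. The second follows by applying the trace inequality
\begin{equation}\label{TRACE}
\|v\|^2_{L^2(\p M)}\le C\big(\|v\|^2+\|v\|\,\|\nabla v\|\big)
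\end{equation}
to $v=\zeta(y/r)u$.

Each $(h^2\Delta)^lu$ lies in $V_\la$ and satisfies the boundary condition, so its $L^2$ norm on $B(x,2h)$
is $O(h^{1/2})$. Elliptic boundary regularity and Sobolev's inequality at scale $h$ give \eqref{M2}.
Finally, the $W^{2,p}$ estimate at scale $h$, with $p>n$, bounds $h|\nabla u(x)|$ by
$C\sup_{B(x,h)}(|u|+|F|)$. By \eqref{F} and \eqref{M2}, $|F|\le Ch^{(3-n)/2}$.
\end{proof}

\section{Reflected spherical waves and point values}\label{WAVESECT}

Fix $x\in M^\circ$ and identify $S_x$ with $S^{n-1}$, whose round metric we call $G_0$. Let $Y(t,\om)$ be
the position at time $t$ of the trajectory starting at $(x,\om)$.

\subsection{Green's formula along rays}

Suppose that for $\om$ in an open set $\Omega$ and $0<t<t_*$, the trajectory meets $\p M$ only
transversally, at finitely many times $t_1(\om)<t_2(\om)<\cdots$. Put $t_0=0$. Then $Y$ is smooth on each
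\emph{sheet} $\{t_k(\om)\le t\le t_{k+1}(\om)\}$. Differentiating $Y(t_k(\om),\om)$ from both sides shows
that at a collision $\p_\om Y$, like $\p_tY$, is replaced by its mirror image. So Gauss's lemma persists:
$Y^*g=dt^2+G(t,\om)$, with $G$ continuous across collisions. Put $J=(\det G/\det G_0)^{1/2}$, and assume
$J>0$. Then $Y$ is a local isometry on each sheet, and we use $\nabla$ and $\Delta$ there as well.

For $b\in C_0^\infty(\Omega)$ and $f\in C_0^\infty(0,t_*)$ we define
$$a=b(\om)J^{-1/2},\qquad W_f(y)=\sum_{Y(t,\om)=y}\sg^kf(t)\,a(t,\om),$$
where $k$ is the index of the sheet. Equivalently,
\begin{equation}\label{PAIR}
\int_Mu\,W_f=\iint\sg^k\,u(Y(t,\om))\,f(t)\,b(\om)\,J^{1/2}\,dt\,d\om .
\end{equation}

\begin{lemma}\label{GREEN}
If $u\in C^\infty(M)$ satisfies the boundary condition, then
$$\int_M(\Delta u)W_f=\int_Mu\,W_{f''}+\ecal(u,f),$$
where
$$|\ecal(u,f)|\le\int_M|u|\sum|f|\,|\Delta a|+\int_{\p M}|u|\sum|f|\,|\nabla a| .$$
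The sums run over preimages under $Y$, and on $\p M$ both adjoining sheets are counted.
\end{lemma}

\begin{proof}
Since $2\p_ta+a\,\p_t\log J=0$, we have $\Delta(fa)=f''a+f\Delta a$ on each sheet. Apply Green's formula
on each sheet to $u\circ Y$ and $\sg^kfa$. Regard $t$ and $a$ as local functions on $M$, and mark the
incoming and outgoing sheets at a collision by $-$ and $+$. On $\p M$ we have $t^+=t^-$, $a^+=a^-$ and
$\p_Nt^+=-\p_Nt^-$. Up to sign, the two boundary integrands add up to
$$(1+\sg)fa\,\p_Nu-(1-\sg)\,u\,f'a\,\p_Nt^--uf\,(\p_Na^-+\sg\,\p_Na^+).$$
The first two terms vanish for either boundary condition.
\end{proof}

\subsection{Short times}

In a Fermi chart, a transversally reflected trajectory lifts to a $C^1$ geodesic $\widetilde Y$ of
$\widetilde M$ that crosses $\p M$, and $\sg^ku(Y)=\tilde u(\widetilde Y)$. In the other charts we put
$\widetilde Y=Y$.

\begin{lemma}\label{SHORT}
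There is a constant $A$ with the following property. Let $0<\ka\le\frac12$, $|\om_n|\ge\ka$ and
$0<t\le\ka^{2A}$. Then $|\p_t\widetilde Y_n|\ge\ka/2$, there is at most one collision, and on each sheet
\begin{equation}\label{S1}
|\widetilde Y-t\om|\le Ct^2,\qquad
\big|(t\p_t)^l\p_\om^\alpha\big(t^{-2}G-G_0\big)\big|\le\ka^{-A}t\quad(l+|\alpha|\le2).
\end{equation}
Moreover $J\asymp t^{n-1}$, and each point of $M$ has at most four preimages in this range of $(t,\om)$.
\end{lemma}

\begin{proof}
The Christoffel symbols are bounded, so $|\p_t\widetilde Y-\om|\le Ct$. For $t\le c\ka$ this gives the
first two assertions and the first bound in \eqref{S1}. Below, $A'$ denotes various fixed exponents.

Before the collision, $\widetilde Y-t\om$ is $t^2$ times a smooth function of $(x,t,\om)$. The collision
time solves $\widetilde Y_n(t_1,\om)=-\operatorname{dist}(x,\p M)$. Here $|\p_t\widetilde Y_n|\ge\ka/2$
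and $\p^\alpha_\om\widetilde Y_n=O(t)$, so implicit differentiation gives
$|\p_\om^\alpha t_1|\le C\ka^{-A'}t_1$ for $|\alpha|\le3$. After the collision, Taylor's formula for the
smooth geodesic flow on the other side gives
\begin{equation}\label{S2}
\widetilde Y-t\om=t_1^2Z_1+t_1(t-t_1)Z_2+(t-t_1)^2Z_3,
\end{equation}
where the $Z_i$ are smooth functions of $(x,\om,t_1,t-t_1)$. On both sheets, therefore,
$$|(t\p_t)^l\p_\om^\alpha(\widetilde Y-t\om)|\le C\ka^{-A'}t^2\qquad(l+|\alpha|\le3).$$
Since $G=g_{ij}(\widetilde Y)\,\p_\om\widetilde Y^i\,\p_\om\widetilde Y^j$ and $g(0)=I$, the second bound
in \eqref{S1} follows for $A$ large.

If $A$ is large, the derivative of the $C^1$ map $z=t\om\mapsto\widetilde Y$ is within $\frac12$ of the
identity. The map is then injective on each of the two convex sets
$\{\pm z_n\ge\ka|z|,\ |z|\le\ka^{2A}\}$. Folding $\widetilde M$ onto $M$ at most doubles the multiplicity.
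\end{proof}

\subsection{The formula for point values}

Fix $0\le\beta\in C_0^\infty(1,2)$ with $\int\beta=1$, and put
$$\beta_r(t)=r^{-1}\beta(t/r),\qquad\sigma=\frac1{n+3},\qquad R=h^{-\sigma},\qquad r_0=Rh.$$

\begin{prop}\label{POINT}
There are constants $c_n\ne0$, $A_1$ and $C$ with the following property. Let $x\in M^\circ$,
$0<\ka\le\frac12$ and $r_0\le r\le\ka^{A_1}$. Let $b\in C^\infty(S^{n-1})$ satisfy $0\le b\le1$,
$\|b\|_{C^2}\le\ka^{-1}$ and $\supp b\subset\{|\om_n|\ge\ka\}$. Put $w=W_{\beta_re^{it/h}}$. Then
\begin{equation}\label{WNORM}
\|w\|\le Cr^{-1/2},\qquad\|w\|_{L^1}\le Cr^{\frac{n-1}2},
\end{equation}
and for all $u\in V_\la$ with $\|u\|=1$,
\begin{equation}\label{PV}
\Big|h^{\frac{n-1}2}u(x)-c_n\int_Muw\Big|\le
C\Big(\|1-b\|_{L^2(S^{n-1})}+r^{1/2}+\ka^{-A_1}h^{\sigma/2}\Big).
\end{equation}
\end{prop}

\begin{proof}
Take $A_1\ge2A+1$, so that Lemma \ref{SHORT} applies for $t\le2r$. For $f$ supported there, the
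multiplicity bound gives $\|W_f\|\le C\|f\|_{L^2}$, and \eqref{WNORM} follows easily. Again $A'$ denotes
various fixed exponents, and we finally choose $A_1$ larger than all of them.

\emph{Step 1: the flat formula.} Let $\Delta_0$ be the Euclidean Laplacian of the chart, and $H$ the
outgoing radial fundamental solution of $\Delta_0+1$. By the asymptotics of Hankel functions, as
$s=|z|\to\infty$,
$$H=c_n's^{-\frac{n-1}2}e^{is}(1+O(s^{-1})),\qquad\p_sH=ic_n's^{-\frac{n-1}2}e^{is}(1+O(s^{-1})),$$
with $c_n'\neq0$. Put $H_h(y)=h^{-n}H(y/h)$ and $\psi(y)=\int_{|y|}^\infty\beta_{r_0}$. Then
$$u(x)=\int\psi H_h\,(h^2\Delta_0+1)\tilde u\,dy
-h^2\int\tilde u\,\big(2\nabla\psi\cdot\nabla H_h+H_h\Delta_0\psi\big)\,dy.$$
For $|y|\le2r_0$ we have $|g-I|\le Cr_0$. Hence \eqref{M2}, applied to $u$ and $F$, gives
$|(h^2\Delta_0+1)\tilde u|\le Cr_0h^{(1-n)/2}$. Also $\int|\psi H_h|\le CR^{(n+1)/2}$, and
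$r_0R^{(n+1)/2}=h^{1/2}$. So the first integral is $O(h^{1/2}h^{(1-n)/2})$. In the second we insert the
asymptotics of $H$, and use $\int_{|y|\le2r_0}|\tilde u|\le Cr_0^{(n+1)/2}$, which follows from
\eqref{M1}. With $c_n=2ic_n'$ we obtain
\begin{equation}\label{FLAT}
h^{\frac{n-1}2}u(x)=c_n\iint\tilde u(t\om)\,\beta_{r_0}(t)\,e^{it/h}\,t^{\frac{n-1}2}\,dt\,d\om+O(h^\sigma).
\end{equation}

\emph{Step 2: deleting directions.} By the Cauchy--Schwarz inequality and \eqref{M1}, inserting $b(\om)$
in \eqref{FLAT} changes the integral by at most
$$\|\tilde u\|_{L^2(|y|\le2r_0)}\,\|\beta_{r_0}\|_{L^2}\,\|1-b\|_{L^2}\le C\|1-b\|_{L^2}.$$

\emph{Step 3: passing to true rays.} For $t\le2r_0$ and $\om\in\supp b$, \eqref{M2} and \eqref{S1} give
$$\big|\tilde u(\widetilde Y)J^{1/2}-\tilde u(t\om)t^{\frac{n-1}2}\big|
\le C\ka^{-A}R^{\frac{n-1}2}\,r_0^2/h=C\ka^{-A}h^{1/2}.$$
In view of \eqref{PAIR}, this proves \eqref{PV} with $W_{\beta_{r_0}e^{it/h}}$ in place of $w$.

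\emph{Step 4: moving outward.} Let $\chi(t)=\int_0^t(\beta_{r_0}-\beta_r)$. Then $|\chi|\le1$ and
$\supp\chi\subset[r_0,2r]$. Lemma \ref{GREEN} with $f=\chi e^{it/h}$ gives
$$2i\int u\,W_{\chi'e^{it/h}}=h^{-1}\int FW_f-h\int u\,W_{\chi''e^{it/h}}-h\,\ecal(u,f).$$
The first term on the right is $O(r^{1/2})$, by \eqref{F}. The function $W_{\beta_\rho'e^{it/h}}$ has
norm $O(\rho^{-3/2})$ and is supported in $B(x,2\rho)$. Taking $\rho=r_0$ and $\rho=r$ and using
\eqref{M1}, we see that the second term is $O(h/r_0)$.

To estimate the last term, consider $\rho\le t\le2\rho$. There \eqref{S1} gives
$$|\Delta a|\le C\ka^{-A'}\rho^{-\frac{n+3}2},\qquad|\nabla a|\le C\ka^{-A'}\rho^{-\frac{n+1}2},$$
while \eqref{M1} gives
$$\int_{B(x,2\rho)}|u|\le C\rho^{\frac{n+1}2},\qquad
\int_{\p M\cap B(x,2\rho)}|u|\le Ch^{-1/2}\rho^{\frac n2}.$$
Summing over $\rho=2^lr_0$, $l\ge0$, we get
$$h|\ecal(u,f)|\le C\ka^{-A'}\sum_\rho\big(h/\rho+(h/\rho)^{1/2}\big)\le C\ka^{-A'}h^{\sigma/2}.$$
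Since $\chi'=\beta_{r_0}-\beta_r$, this completes the proof.
\end{proof}

\section{Defect measures and returning directions: Proof of Theorem \ref{GENERAL}}\label{DEFSECT}

\subsection{Propagation of singularities}

We identify vectors with covectors, and a unit vector at the boundary with its mirror image. For a set $K$
of unit vectors, let $\Phi^t(K)$ be the set of positions in phase space, at time $t$, of all trajectories
starting in $K$. We use two results of Melrose and Sj\"ostrand. Both hold for any smooth boundary and
either boundary condition; see \cite{MS1,MS2}, and also \cite[\S\S24.3, 24.5]{Ho}.

\begin{itemize}
\item[(P1)] The relation $\{(t,z,z'):z'\in\Phi^t(\{z\})\}$ is closed.
\item[(P2)] Let $v\in L^2(M)$ have compact support in $M^\circ$, and let $K\subset SM^\circ$ be its wave
front set. Over $M^\circ$, the wave front set of $e^{-itP}v$ is contained in $\Phi^t(K)$. Moreover
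$e^{-itP}v$ is smooth up to the boundary near each point of $\p M$ over which $\Phi^t(K)$ has no element.
\end{itemize}

Statement (P2) is the propagation theorem applied to the negative frequency part of $\cos(tP)v$. In this
section $Q$ and $Q'$ are classical pseudodifferential operators of order zero, with kernels compactly
supported in $M^\circ\times M^\circ$. An operator that is bounded on $L^2$ and has range in $C^\infty(M)$
is compact, by the closed graph theorem. So (P2) implies:
\begin{itemize}
\item[(P3)] If $\Phi^t(\WF Q)\cap\WF Q'=\emptyset$, then $Q'e^{-itP}Q$ is compact. If
$\Phi^t(\WF Q)\subset SM^\circ$ and $Q'$ is microlocally the identity near this set, then
$(I-Q')e^{-itP}Q$ is compact.
\end{itemize}

\subsection{The defect measure}

Suppose that the conclusion of Theorem \ref{GENERAL} fails at $x_0$. Then along a sequence
$h=\la^{-1}\to0$ there are $\delta_h\to0$ and $x_h\to x_0$ with $\Sigma(\la,\delta_h;x_h)\ge c_0\la^{n-1}$,
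for some $c_0>0$. By duality there are real unit vectors $u_h$, with spectrum in
$[\la-\delta_h,\la+\delta_h]$, such that $h^{(n-1)/2}(|u_h|+h|\nabla u_h|)(x_h)$ is bounded below. By
\eqref{M3} we may move $x_h$ by $O(h)$ and decrease $c_0$ so that
\begin{equation}\label{BIG}
x_h\in M^\circ,\qquad h^{\frac{n-1}2}|u_h(x_h)|\ge c_0>0.
\end{equation}
We have $u_h\rightharpoonup0$, and for each fixed $t$,
\begin{equation}\label{QM}
\|e^{it(\la-P)}u_h-u_h\|\to0.
\end{equation}
After passing to a subsequence there is a microlocal defect measure \cite{Ge}. This is a positive Radon
measure $\mu$ on $SM^\circ$, of mass at most $1$, such that $\langle Qu_h,u_h\rangle\to\int q\,d\mu$
whenever $Q$ has principal symbol $q$.

\begin{lemma}\label{TRANSPORT}
Let $K\subset SM^\circ$ be compact.
\begin{itemize}
\item[(i)] If $\Phi^t(K)\subset SM^\circ$, then $\mu(K)\le\mu(\Phi^t(K))$.
\item[(ii)] If $\Phi^t(K)\cap K=\emptyset$ for all large $t$, then $\mu(K)=0$.
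\end{itemize}
\end{lemma}

\begin{proof}
Let $Q$ have principal symbol $0\le q\le1$, equal to $1$ on $K$, and let $\WF Q$ lie in a small
neighborhood of $K$. Put $v_h=Q^*Qu_h$ and $m=\int q^2d\mu\ge\mu(K)$. Then $\limsup\|v_h\|^2\le m$. By
\eqref{QM}, for each fixed $t$,
\begin{equation}\label{LIM}
\langle e^{it(\la-P)}v_h,u_h\rangle\to m.
\end{equation}

(i) Let $Q'$ be microlocally the identity near $\Phi^t(K)$, with principal symbol $0\le q'\le1$. If
$\WF Q$ is close enough to $K$, then (P1) and (P3) allow us to insert $Q'$ in front of $e^{it(\la-P)}$ in
\eqref{LIM}. The Cauchy--Schwarz inequality gives $m\le m^{1/2}(\int q'^2d\mu)^{1/2}$. Now let $q'$
decrease to the indicator function of the compact set $\Phi^t(K)$.

(ii) Fix a large $T$ and an integer $L$. If $\WF Q$ is close enough to $K$, then (P1) and (P3) show that
the inner products of distinct vectors $e^{ilT(\la-P)}v_h$, $1\le l\le L$, tend to zero. Summing
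\eqref{LIM} over these times gives $Lm\le(Lm)^{1/2}$. Hence $\mu(K)\le1/L$ for every $L$.
\end{proof}

\subsection{The flux measure}

Let $D\subset S_{x_0}$ be compact. For some $s_D>0$, the geodesic flow embeds $(0,s_D)\times D$ in
$SM^\circ$. For $0<s<s'<s_D$, let $\Gamma(D;s,s')$ be the image of $[s,s']\times D$. By Lemma
\ref{TRANSPORT}(i), used for both signs of $t$, the pull-back of $\mu$ to $(0,s_D)\times D$ is invariant
under translation in the first variable. So there is a Borel measure $\nu$ on $S_{x_0}$ such that
\begin{equation}\label{NU}
\mu(\Gamma(D;s,s'))=(s'-s)\,\nu(D).
\end{equation}
By \eqref{M1}, $s\,\nu(D)=\mu(\Gamma(D;s,2s))\le Cs$ with $C$ independent of $D$. Thus $\nu$ is finite.

\begin{prop}\label{FLUX}
The measure $\nu$ has the following properties.
\begin{itemize}
\item[(i)] It is not singular with respect to surface measure.
\item[(ii)] It is carried by $\rcal_{x_0}$.
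\item[(iii)] If trajectories are determined by their initial data, it is $\eta_{x_0}$-invariant.
\end{itemize}
\end{prop}

Properties (i) and (ii) contradict hypothesis (a), while (i) and (iii) contradict hypothesis (b). So
Theorem \ref{GENERAL} follows from this proposition.

\begin{proof}
(i) We use one chart for all the points $x_h$. Put $\om^+=\om$ if $x_0\in M^\circ$, and
$\om^+=(\om',|\om_n|)$ if $x_0\in\p M$. Suppose that $\nu$ is singular, and let $\e>0$. By regularity there
is a compact set $D\subset S_{x_0}\cap\{\om_n\ne0\}$ with $\nu(D)\le\e^2$, whose interior has complement of
surface measure less than $\e^2$. So there is a smooth function $0\le b\le1$ with
$\|1-b\|_{L^2}\le C\e$, such that $\om^+\in D$ for all $\om\in\supp b$. Fix $\ka$ and then $r\le\e^2$, so
small that Proposition \ref{POINT} applies and $4r<s_D$. Let $w_h$ be the corresponding wave centered at
$x_h$.

For $r/2\le t\le3r$ and $\om$ near $\supp b$, the maps $Y$ centered at $x_h$ converge in $C^\infty$ to
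$\exp_{x_0}(t\om^+)$. If $x_0\in\p M$ and $\om_n<0$, this follows from \eqref{S2}, because $t_1\to0$ in
$C^\infty$. The limit is an embedding into $M^\circ$ on each of the two parts $\pm\om_n>0$. Hence $w_h$ is
a sum of two terms $a_he^{i\varphi_h/h}$, whose amplitudes and phases converge in $C^\infty$. The
amplitudes are supported in a fixed compact subset of $M^\circ$. On their supports,
$(y,\nabla\varphi_h(y))$ approaches $\Gamma=\Gamma(D;r,2r)$.

If $Q$ is microlocally the identity near $\Gamma$, then $\|(I-Q)w_h\|\to0$ by non-stationary phase. So
$|\int u_hw_h|\le\|w_h\|\,\|Q^*u_h\|+o(1)$. Let the symbol of $Q$ decrease to the indicator function of
$\Gamma$. By \eqref{WNORM} and \eqref{NU},
$$\limsup_{h\to0}\Big|\int u_hw_h\Big|\le Cr^{-1/2}\mu(\Gamma)^{1/2}=C\nu(D)^{1/2}\le C\e.$$
Now \eqref{PV} and \eqref{BIG} give $c_0\le C\e$, which is false for small $\e$.

(ii) For a compact ball $B\subset S_{x_0}$ and an integer $T\ge1$, let $D_{B,T}$ be the set of $\om\in B$
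such that no trajectory from $(x_0,\om)$ leaves $x_0$ in a direction of $B$ at a time $\ge T$. By (P1) this
is a Borel set. The complement of $\rcal_{x_0}$ is a countable union of such sets. Let $D\subset D_{B,T}$
be compact, and let $K=\Gamma(D;s,2s)$ with $s$ small. A trajectory that runs from $K$ to $K$ in time $t$
extends backward to one that starts in $D$, and leaves $x_0$ again in a direction of $D$ at a time
$\ge t-s$. So $\Phi^t(K)\cap K=\emptyset$ for $t\ge T+s$. By Lemma \ref{TRANSPORT}(ii) and \eqref{NU},
$\nu(D)=0$. Inner regularity gives $\nu(D_{B,T})=0$.

(iii) Write $\eta=\eta_{x_0}$, and let $\tau$ be the first return time. By (ii), both are defined
$\nu$-almost everywhere. Let $D$ be a compact set on which they are defined and continuous. Fix $s$ with
$4s<\min(s_D,s_{\eta D})$, and fix $0<\e<1$. If $D'\subset D$ is compact and $|\tau-t|\le\e s$ on $D'$, then
$$\Phi^t\big(\Gamma(D';2s,3s)\big)\subset\Gamma\big(\eta D';(2-\e)s,(3+\e)s\big).$$
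By Lemma \ref{TRANSPORT}(i), $\nu(D')\le(1+2\e)\nu(\eta D')$. Up to a $\nu$-null set, $D$ is a countable
disjoint union of such sets $D'$, and their images are disjoint because $\eta$ is injective. Summing and
letting $\e\to0$ gives $\nu(D)\le\nu(\eta D)$. By Lusin's theorem, $\nu(\eta^{-1}E)\le\nu(E)$ for every
Borel set $E\subset S_{x_0}$. The same holds for the complement of $E$, and
$\nu(\eta^{-1}S_{x_0})=\nu(S_{x_0})<\infty$. So equality holds.
\end{proof}

\section{Wave fronts in dispersing billiards}\label{GEOMSECT}

From now on $M$ is a dispersing billiard and $x\in M^\circ$. We lift trajectories to the universal cover of
$X$, and call the closed lifts of the removed domains \emph{obstacles}. Distinct obstacles are at distance
at least $\ell_0$, for some $0<\ell_0\le1$. By convexity, a geodesic that enters or leaves an obstacle
transversally does so only once.

A \emph{collision} means a transversal one. At a tangency the trajectory continues straight on. Collisions
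occur at times $t_k$, at angles $\theta_k$ to the normal, and $t_{k+1}-t_k\ge\ell_0$ for $k\ge1$. The
\emph{itinerary} is the sequence of obstacles at which they occur, and the segments between them are
\emph{flights}. We define $G$ and $J$ along every trajectory by varying $\om$ with the itinerary held fixed,
ignoring all other obstacles.

\subsection{Expansion and multiplicity}

The next lemma consists of standard facts. Part (i) is Sinai's dispersing mechanism (see \cite{CM}), and
the convexity argument in (ii) is of the kind used in \cite{BFK}.

\begin{lemma}\label{FRONT}
\begin{itemize}
\item[(i)] We have $G\ge t^2G_0$, and hence $J\ge t^{n-1}$. The function $J$ increases with $t$, and
$J(t_k+\ell_0,\om)\ge c\,J(t_k,\om)/\cos\theta_k$.
\item[(ii)] There is $C_1$ such that each $y\in M$ equals $Y(t,\om)$ for at most $Ce^{C_1s}$ pairs
$(t,\om)$ with $0<t\le s$. Consequently, for measurable $\psi\ge0$,
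\begin{equation}\label{AREA}
\int_0^s\!\!\int_{S^{n-1}}\psi(Y)\,J\,d\om\,dt\le Ce^{C_1s}\int_M\psi .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\bcal$ be the shape operator of the wave front, that is, the Hessian of the local function $t$
restricted to $(\p_tY)^\perp$. Then $\p_tG=2G\bcal$ and $\p_t\log J=\operatorname{tr}\bcal$. During a
flight $\bcal'+\bcal^2\ge0$, because the curvature is nonpositive.

At a collision, $t^+-t^-$ vanishes on the boundary of the obstacle, and its derivative in the normal
direction into $M$ is $2\cos\theta_k$. For $Z$ tangent to that boundary, therefore,
$$\bcal^+(Z^+,Z^+)-\bcal^-(Z^-,Z^-)=2\cos\theta_k\,\mathrm{II}(Z,Z)\ge c\cos\theta_k\,|Z|^2.$$
Here $Z^\pm$ are the projections of $Z$ orthogonal to the two rays, and they are mirror images of each
other. Thus $\bcal$ can only increase at a collision, and Riccati comparison with flat space gives
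$\bcal\ge t^{-1}I$ for all $t$. This proves all but the last assertion.

For $Z$ in the plane of incidence we have $|Z^+|=|Z|\cos\theta_k$. So $\bcal^+$ has an eigenvalue at least
$c/\cos\theta_k$. Comparison with flat space on the next flight gives
$$J(t_k+\ell_0)\ge J(t_k)\det(I+\ell_0\bcal^+)\ge c\,J(t_k)/\cos\theta_k.$$

(ii) Fix lifts of $x$ and $y$ and an itinerary $\ocal_1,\dots,\ocal_k$. The function
$$\mathbf L(p)=d(x,p_1)+d(p_1,p_2)+\dots+d(p_k,y)$$
is convex on $\ocal_1\times\dots\times\ocal_k$. Let $p$ be the tuple of collision points of a trajectory
from $x$ to $y$ with this itinerary. By the law of reflection, $\nabla_{p_i}\mathbf L$ is $2\cos\theta_i$
times the unit normal pointing into $\ocal_i$. The obstacles are strictly convex, so $\mathbf L$ has
positive derivative at $p$ along the geodesic to any other tuple $p'$. Hence $p$ is the strict minimum of
$\mathbf L$, and there is at most one such trajectory.

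At most $Ce^{Cs}$ lifts of $y$ lie within distance $s$ of $x$. To count itineraries, round each flight time
up to an integer $m_i\ge1$. Then $k$ and $\sum m_i$ are at most $C(1+s)$, so there are at most $Ce^{Cs}$
sequences $(m_i)$. Given $m_i$ and the previous obstacle (or $x$), there are at most $Ce^{Cm_i}$ choices for
$\ocal_i$. This proves the bound on multiplicity. The area formula, applied to each itinerary, gives
\eqref{AREA}.
\end{proof}

\subsection{Deleting the nearly glancing directions}

\begin{lemma}\label{CUTOFF}
There is $C_2$ such that, for all large $T$ and all $x\in M^\circ$, there is $b\in C^\infty(S^{n-1})$ with
$0\le b\le1$ and the following properties.
\begin{itemize}
\item[(i)] $\|1-b\|_{L^2}^2\le Ce^{-T}$.
\item[(ii)] $\|b\|_{C^2}\le e^{C_2T}$, and $|\om_n|\ge e^{-C_2T}$ on $\supp b$.
\item[(iii)] For $\om$ near $\supp b$ and $t<T+1$, the trajectory meets $\p M$ only transversally. For
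$0<r<1$ and $r\le t<T+1$, we have $|\nabla a|+|\Delta a|\le e^{C_2T}r^{-C_2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\ka_0=e^{-T}$ and $s_0=(\ka_0/2)^{2A}$, so that Lemma \ref{SHORT} applies when $|\om_n|\ge\ka_0/2$ and
$t\le s_0$. Put $\gamma=e^{-LT}$, where the large constant $L$ will be chosen below. Consider the
trajectory of $\om$ on the time interval $[0,T+2]$, cut into flights at its collisions. We call $\om$
\emph{good} if:
\begin{itemize}
\item[(G1)] $|\om_n|\ge\ka_0$;
\item[(G2)] $\prod_{t_k\le T+2}\cos\theta_k\ge\gamma$;
\item[(G3)] for $s_0\le t\le T+1$, the point $Y(t,\om)$ is at distance at least $\gamma$ from every
obstacle, except those hit at the ends of the current flight.
\end{itemize}

\emph{Most directions are good.} In this part of the proof the constants do not depend on $L$. Condition
(G1) fails on a set of measure $O(e^{-T})$.

Suppose that (G1) holds and (G2) fails. Before time $s_0$ there is at most one collision, and it has
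$\cos\theta\ge\ka_0/4$. There are $O(T)$ later collisions, and $J(s_0)\ge s_0^{n-1}$. So Lemma
\ref{FRONT}(i) gives $J\ge e^{-CT}\gamma^{-1}$ for $T+3\le t\le T+4$. By \eqref{AREA} with $\psi=1$, these
directions have measure at most $e^{CT}\gamma$.

Suppose that (G3) fails at time $\bar t$ for an obstacle $\ocal$, and let $d(t)$ be the distance from
$Y(t,\om)$ to $\ocal$. Take $L$ so large that $\sqrt\gamma\le s_0/2$. The flight ends at time $0$, at time
$T+2$, or on obstacles other than $\ocal$. It therefore contains the interval $|t-\bar t|\le\sqrt\gamma$.
On this interval $d\ge0$ and $|d''|\le C$, so
$$d(\bar t+s)+d(\bar t-s)\le2d(\bar t)+Cs^2\le C\gamma\qquad(|s|\le\sqrt\gamma).$$
Thus the trajectory spends time $2\sqrt\gamma$ within distance $C\gamma$ of $\p M$, at times when
$J\ge(s_0/2)^{n-1}$. This layer has volume $O(\gamma)$. By \eqref{AREA}, these directions have measure at
most $e^{CT}\sqrt\gamma$.

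We now fix $L$ so large that the directions which are not good have measure $O(e^{-T})$.

\emph{Good directions are stable.} Let $\om$ be good. Put $\ell_k=t_k-t_{k-1}$ and
$\Lambda_k=Ce^{C\ell_k}/\cos\theta_k\ge2$. By (G2), $\prod\Lambda_k\le e^{CT}$. Consider the map which sends
the unit vector at the start of the $k$th flight to the flight time and the reflected vector on $\ocal_k$,
all other obstacles being ignored. The flight time is a zero of the signed distance to $\ocal_k$ along the
geodesic. At this zero the time derivative of the distance is $-\cos\theta_k$. The geodesic flow of $X$ for
times up to $\ell_k+1$ has $C^3$ norm at most $Ce^{C\ell_k}$. By the implicit function theorem there is a
fixed exponent $p$ such that the map is smooth on a ball of radius $\Lambda_k^{-p}$, with derivatives of
orders $1$ to $3$ bounded by $\Lambda_k^p$, and the collision remains transversal there. By the chain rule,
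the corresponding derivatives of the successive compositions are bounded by
$\prod(C\Lambda_k^{3p})\le e^{CT}$.

Hence there is $\varrho=e^{-C'T}$, independent of $x$ and $\om$, with the following properties. Every
direction within $3\varrho$ of $\om$ has last component of the same sign as $\om_n$ and of modulus at least
$\ka_0/2$. It launches a reflected ray with the itinerary of $\om$, and up to time $T+2$ this ray stays
within $\gamma/2$ of $Y(t,\om)$. On each sheet, the derivatives of these rays in time and direction, of
orders $1$ to $3$, are at most $e^{CT}$.

These rays are true billiard trajectories, without tangencies, up to time $T+1$. For $t\ge s_0$, (G3) keeps
them away from all obstacles but those at the ends of the current flight, and by convexity they meet the
latter only at the collisions. For $t\le s_0$, only the obstacle nearest to $x$ is within reach. Suppose
that it is not the one at the end of the first flight. By Lemma \ref{SHORT}, either the rays all move away
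from it, or they all approach it monotonically. In the second case their distance from it is at least its
value at time $s_0$, which is positive by (G3).

\emph{The cutoff.} Let $b$ be the mollification, at scale $\varrho$, of the indicator function of the
$\varrho$-neighborhood of the good set. Then $b=1$ at good directions, $\supp b$ lies within $2\varrho$ of
the good set, and $\|b\|_{C^2}\le C\varrho^{-2}$. This gives (i), (ii) and the first part of (iii). Near
$\supp b$, the metric $G$ and its first two derivatives are bounded by $e^{CT}$, and $G\ge r^2G_0$ for
$t\ge r$. Computing $\nabla a$ and $\Delta a$ in the coordinates $(t,\om)$ gives the second part of (iii).
\end{proof}

\section{Logarithmic sup norm bounds: Proof of Theorem \ref{LOG}}\label{LOGSECT}

Let $T=c_*\log\la$, where $0<c_*<1$ will be fixed last. No other constant depends on $c_*$. Let
$x\in M^\circ$, and let $b$ be given by Lemma \ref{CUTOFF}. Put $\ka=e^{-C_2T}$ and $r=e^{-C_3T}$, with
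$C_3\ge1$ so large that
\begin{equation}\label{R}
r\le\ka^{A_1},\qquad e^{C_1T}r^{\frac{n-1}2}\le1.
\end{equation}
If $c_*$ is small, then $r\ge r_0$ and Proposition \ref{POINT} applies. Define
$$f(s)=\beta_r(s)e^{is/h},\qquad f_1(s)=\beta_r'(s)e^{is/h},$$
and for $0\le t\le T$ put
$$w(t)=W_{f(\cdot-t)},\qquad v(t)=W_{f_1(\cdot-t)}.$$
Thus $w(0)$ is the wave in Proposition \ref{POINT}, and $\p_tw=-ih^{-1}w-v$. By Lemma \ref{FRONT},
$\|w(t)\|+\|v(t)\|\le e^{CT}$.

\subsection{Propagation up to time $T$}

\begin{lemma}\label{PROP}
For $0\le t\le T$, we have $\|w(t)-e^{-itP}w(0)\|\le e^{CT}h^{1/2}$.
\end{lemma}

\begin{proof}
Let $w_j(t)$ and $v_j(t)$ be the coefficients of $w(t)$ and $v(t)$ in the basis $\{\phi_j\}$. By Lemma
\ref{GREEN},
$$w_j''+\la_j^2w_j=e_j,\qquad e_j(t)=-\ecal(\phi_j,f(\cdot-t)).$$
Let $u$ be a finite linear combination of eigenfunctions. Lemmas \ref{GREEN}, \ref{FRONT}(ii) and
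\ref{CUTOFF}(iii), together with \eqref{TRACE}, give
$$|\ecal(u,f(\cdot-t))|\le e^{CT}\big(\|u\|+\|u\|_{L^2(\p M)}\big)\le e^{CT}h^{-1/2}\|(1+hP)u\|.$$
By duality, the sequence $e_j/(1+h\la_j)$ has $\ell^2$ norm at most $e^{CT}h^{-1/2}$. Now put
$$z_j=\frac{ih\,(w_j'-i\la_jw_j)}{1+h\la_j}=w_j-\frac{ih\,v_j}{1+h\la_j}.$$
Then $z_j'+i\la_jz_j=ih\,e_j/(1+h\la_j)$. By Duhamel's formula, $z=\sum z_j\phi_j$ satisfies
$\|z(t)-e^{-itP}z(0)\|\le Te^{CT}h^{1/2}$. Finally, $\|z(t)-w(t)\|\le h\|v(t)\|\le he^{CT}$.
\end{proof}

\subsection{The returning wave}

\begin{lemma}\label{RETURN}
We have $\displaystyle\int_0^T|\langle w(t),w(0)\rangle|\,dt\le C$.
\end{lemma}

\begin{proof}
Since $\int\beta_r=1$, for each $y\in M$ we have
$$\int_0^T|w(t,y)|\,dt\le\sum_{\substack{Y(s,\om)=y\\ r\le s\le T+1}}J(s,\om)^{-1/2}.$$
By Lemma \ref{FRONT} there are $O(1)$ terms with $s\le1$, each at most $r^{-(n-1)/2}$. There are
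$O(e^{C_1T})$ other terms, each at most $1$. By \eqref{R}, the sum is $O(r^{-(n-1)/2})$. On the other hand,
$\|w(0)\|_{L^1}\le Cr^{(n-1)/2}$ by \eqref{WNORM}.
\end{proof}

\subsection{Completion of the proof}

Let $\Pi$ be the spectral projection of $P$ onto $[\la-T^{-1},\la+T^{-1}]$. Choose a Schwartz function
$\rho\ge0$ with $\rho\ge1$ on $[-1,1]$ and $\supp\hat\rho\subset[-1,1]$. By Fourier inversion and Lemmas
\ref{PROP} and \ref{RETURN},
\begin{align*}
\|\Pi w(0)\|^2&\le\big\langle\rho(T(P-\la))w(0),w(0)\big\rangle\\
&\le\frac CT\int_0^T|\langle e^{-itP}w(0),w(0)\rangle|\,dt\le\frac CT+e^{CT}h^{1/2}.
\end{align*}
Let $u$ be a real unit vector in the range of $\Pi$. Then $|\int u\,w(0)|\le\|\Pi w(0)\|$. By \eqref{PV}
and Lemma \ref{CUTOFF}(i),
$$h^{\frac{n-1}2}|u(x)|\le C\big(T^{-1/2}+e^{-T/2}+e^{CT}h^{\sigma/2}\big).$$
We now fix $c_*$ so small that $e^{CT}\le h^{-\sigma/4}$. The right side is then $O((\log\la)^{-1/2})$,
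uniformly for $x\in M^\circ$. By continuity the bound holds on all of $M$, and by \eqref{M3} it also holds
with $h\nabla u$ in place of $u$. The range of $\Pi$ contains every $\phi_j$ with
$|\la_j-\la|\le1/\log\la$. Taking the supremum over $u$, for the value and for each component of the
gradient, gives
$$\Sigma\Big(\la,\frac1{\log\la};x\Big)\le C\,\frac{\la^{n-1}}{\log\la},\qquad x\in M.$$
This proves Theorem \ref{LOG}. \qed

\end{document}
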